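# Asymptotic behavior of a Stokes flow in a domain perforated by arbitrary obstacles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the Stokes system with the no-slip condition in an arbitrary sequence of open subsets of a bounded set of $\mathbb R^n$. Nothing is assumed on the size, shape or separation of the obstacles. For $n=2$ and $n=3$ we prove that, along a subsequence, the limit problem is always Brinkman's law. For every $n\ge4$ we show that this is false: tubes of vanishing radius can transmit the pressure and produce a nonlocal limit.

## Comportement asymptotique d'un écoulement de Stokes dans un domaine perforé par des obstacles arbitraires

**Résumé.** Pour une suite quelconque d'ouverts d'un borné de $\mathbb R^n$, toute limite du problème de Stokes est une loi de Brinkman si $n\le3$. Ce résultat est faux si $n\ge4$.

## Version française abrégée

Nous examinons l'obstacle à chaque échelle et comparons sa capacité à une valeur critique. En dessous de cette valeur, un correcteur permet d'estimer la pression. Au-dessus, on dispose d'une inégalité de Hardy. Si $n\le3$, une longue chaîne d'obstacles capable de canaliser la pression a une capacité suffisante pour arrêter le fluide autour d'elle. La limite incompressible du système de Lamé est alors uniforme par rapport à l'ouvert (Théorème 2), d'où la loi de Brinkman (Théorème 1). Si $n\ge4$, un arbre de cylindres minces fournit un contre-exemple (Théorème 3).

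## 1. Position of the problem and notation

Let $D\subset\mathbb R^n$, $n\ge2$, be bounded and open. For an open set $\Omega\subset D$, let $\mathcal V(\Omega)$ be the space of divergence-free fields of $C_c^\infty(\Omega)^n$, and let $V(\Omega)$ be its closure in $H^1_0(\Omega)^n$. Functions of $H^1_0$ are extended by zero and taken quasi-continuous. For $f\in H^{-1}(D)^n$, the Stokes problem is
$$u\in V(\Omega),\qquad \int\nabla u:\nabla v=\langle f,v\rangle\quad\forall v\in V(\Omega).\tag{1}$$

Let $\mu\ge0$ be a Borel measure on $D$, possibly infinite, which vanishes on sets of zero capacity. Let $M$ be a Borel field of nonnegative symmetric matrices. Denote by $\mathcal E$ the space of divergence-free $v\in H^1_0(D)^n$ with $\int Mv\cdot v\,d\mu<\infty$. Brinkman's problem is
$$u\in\mathcal E,\qquad \int\nabla u:\nabla v+\int Mu\cdot v\,d\mu=\langle f,v\rangle\quad\forall v\in\mathcal E.\tag{2}$$
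A sequence of open sets $\Omega_j\subset D$ *obeys Brinkman's law* if, for some $\mu$ and $M$ and for every $f$, the solutions of (1) in $\Omega_j$ converge weakly in $H^1_0(D)^n$ to the solution of (2). The question is whether every sequence has a subsequence which obeys Brinkman's law.

For the Lamé problem with parameter $\alpha\ge0$,
$$u^\alpha\in H_0^1(\Omega)^n,\qquad\int\nabla u^\alpha:\nabla v+\alpha\int\operatorname{div}u^\alpha\operatorname{div}v=\langle f,v\rangle\quad\forall v\in H_0^1(\Omega)^n,\tag{3}$$
the answer is known.

**Theorem A** ([9], [10] for $\alpha=0$; [5] for systems). *Every sequence $(\Omega_j)$ has a subsequence for which there exist a measure $\mu$ as above and bounded, uniformly positive, symmetric matrix fields $M_\alpha$, $\alpha\in\mathbb N$, with $M_0=I$, such that the following holds. Set $X=H^1_0(D)\cap L^2_\mu$. For every $f$ and $\alpha$, the solutions of (3) in $\Omega_j$ converge weakly to the solution of the same problem posed in $X^n$, with $\int M_\alpha u\cdot v\,d\mu$ added to the left-hand side. Equivalently, the energies $\Gamma$-converge for the weak topology. Moreover, there is $w_*\in X$ such that every element of $X$ vanishes quasi-everywhere on $\{w_*=0\}$.*

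We write $\|\cdot\|$ for the $L^2$ norm, $\|v\|_X^2=\|\nabla v\|^2+\int|v|^2d\mu$, $\langle h\rangle_E$ for the mean of $h$ on $E$, and $\mathcal M$ for the maximal operator. The constants $c$, $C$ and those hidden in $\lesssim$ depend only on $n$, unless otherwise stated. We fix a radial $\beta\ge0$ in $C_c^\infty(B(0,1))$ with integral $1$, and set $\beta_r=r^{-n}\beta(\cdot/r)$ and $\beta_{x,r}=\beta_r(\cdot-x)$.

## 2. The results and some comments

**Theorem 1.** *Let $n\in\{2,3\}$. Every sequence of open subsets of $D$ has a subsequence which obeys Brinkman's law. One can take for $\mu$ the measure of Theorem A, which is determined by the Laplace operator, and then*
$$M\ge I,\qquad \int Mv\cdot v\,d\mu\le C\|v\|_X^2\quad\forall v\in X^n.$$
*In particular $\mathcal E=\{v\in X^n:\operatorname{div}v=0\}$.*

**Theorem 2.** *Let $n\in\{2,3\}$. The solutions of (1) and (3) satisfy*
$$\lim_{\alpha\to\infty}\ \sup_{\Omega\subset D\text{ open}}\ \sup_{\|f\|\le1}\|\nabla(u^\alpha-u)\|=0.$$

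**Theorem 3.** *Let $n\ge4$ and let $D$ be a ball. There are open sets $\Omega_j\subset D$ for which the solutions of (1) converge weakly for every $f$, but which do not obey Brinkman's law for any $\mu$ and $M$.*

In Theorem 1, $f$ may be replaced by a strongly convergent sequence. The result therefore also identifies the limits of solutions of the stationary Navier–Stokes equations. The proof gives $M=\lim_{\alpha\to\infty}M_\alpha$.

The method has an analogue in the Note [6] of Casado-Díaz, Luna-Laynez and Murat on a thin beam clamped on a small patch. There the patch is examined at its own scale and its capacity is compared with a critical value. According to the outcome, the patch is invisible, acts as a penalization, or enforces the Dirichlet condition. Here a similar comparison is made in every dyadic cube. Below a threshold we use a corrector built from the capacitary potential, and above it we use Hardy's inequality.

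The dimension enters through thin tubes, which can carry a large pressure over a long distance. In $\mathbb R^3$, a tube of radius $a$ has relative capacity of order $1/l$ at scale $2^la$. Since $\sum1/l$ diverges, the tube stops the surrounding fluid, and no power is left to feed it. For $n\ge4$ the corresponding series converges.

For coercive equations and systems, the passage from periodic holes [8] to arbitrary domains was made in [10], [9], [5]. For the Stokes system, the derivations of Brinkman's law [3] that we know all make assumptions on the obstacles. They cover periodic or separated particles [17], [1], [11], separated particles of varying shapes [12], [16], random balls which may overlap [13], and recently slender bodies and trusses [15]. Theorem 1 removes all such assumptions in the physical dimensions. Theorem 3 shows that this is impossible in the others. Nonlocal limits created by thin fibers are known for media with unbounded coefficients [4], whereas the coefficients in Theorem 3 are constant.

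We borrow the superposition of segments from Bogovskii [2], velocity averaging from [14], and the Hardy inequality of Lemma 2 from [7]. We also use the classical stopping time by principal cubes and a radial projection argument of Beurling type.

## 3. A corrector for an obstacle of small capacity

In this section $n\ge2$ is arbitrary and $B_r=B(0,r)$.

**Lemma 1.** *There is $\varepsilon_0(n)>0$ with the following property. To every $\varphi\in H^1_0(B_4)$ with $\|\nabla\varphi\|\le\varepsilon_0$ one can associate $\psi:\mathbb R^n\to[0,1]$, with $\|1-\psi\|_{H^1}\lesssim\|\nabla\varphi\|$ and $\psi=0$ a.e. on $B_1\cap\{\varphi\ge\frac12\}$, such that the following holds.*

*Let $\|\nabla\varphi\|\le\varepsilon\le\varepsilon_0$ and $b\in C_c^\infty(B_1)^n$. Let $h$ have integral zero and vanish outside $B_1\cap\{\psi>0\}$, and assume*
$$\|b\|_{C^2}+\|h\|_\infty\le A,\qquad\|h-\operatorname{div}b\|_{H^1}\le A\varepsilon .$$
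*Then there is $w\in H^1(\mathbb R^n)^n$, vanishing a.e. outside $B_1\cap\{\varphi<\frac12\}$, with*
$$\operatorname{div}w=h,\qquad\|\nabla(w-b)\|\lesssim A\varepsilon .$$

*Proof.* We take $A=1$ and denote by $\langle\cdot\rangle$ the average over $\omega\in S^{n-1}$. Call $F(x,\omega)$ *small* if $|F|\lesssim1$ and $\langle\|F\|^2_{H^{1/2}(\mathbb R^n)}\rangle\lesssim\varepsilon^2$. By the definition of $H^{1/2}$ through differences, smallness is preserved by sums, products and averages, by multiplication by bounded Lipschitz functions of $x$, and by composition with Lipschitz functions vanishing at $0$.

We repeatedly use
$$\langle(1+|\omega\cdot\xi|^2)^{-1}\rangle\lesssim(1+|\xi|)^{-1}.\tag{4}$$
By Cauchy–Schwarz in $\omega$ and Plancherel, (4) gives the averaging lemma:
$$F\text{ and }\omega\cdot\nabla F\text{ small}\ \Longrightarrow\ \|\langle\omega F\rangle\|_{H^1}\lesssim\varepsilon.\tag{5}$$

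*Step 1: the lines which meet the obstacle.* Fix an even cut-off $\theta\in C_c^\infty(\mathbb R)$ equal to $1$ on $[-6,6]$, and set
$$Y(x,\omega)=\int|\nabla\varphi|(x+t\omega)\theta(t)\,dt,\qquad s=\min(1,Y),\qquad\rho=\langle Y\rangle .$$
The Fourier multiplier defining $Y$ is $\hat\theta(\omega\cdot\xi)$. So (4) shows that $s$ is small and that $\|\rho\|_{H^1}\lesssim\|\nabla\varphi\|$. In $B_2$, the function $s$ is even in $\omega$ and constant along lines of direction $\omega$. Also $s=1$ a.e. in $B_2$ where $\varphi\ge\frac12$, because $Y\ge2\varphi$ there.

Let $\rho_0=\rho_0(n)\in(0,1)$ be chosen below, and set
$$\psi=\min\big(1,(2-2\rho/\rho_0)_+\big),\qquad E=B_1\cap\{\rho<\rho_0\},\qquad m=\beta\psi\Big/\!\int\beta\psi .$$
If $\varepsilon_0$ is small in terms of $\rho_0$, then $m\le2\beta$ and $m-\beta$ is small.

*Step 2: a first correction.* Let $\chi\in C_c^\infty(B_4)$ equal $1$ on $B_2$. Define $s'$ like $s$, with $\chi\rho/\rho_0$ in place of $\varphi$. Set
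$$w_0=n\langle(1-s')(b\cdot\omega)\omega\rangle,\qquad\text{so that}\quad\operatorname{div}w_0=n\langle(1-s')\,\omega\cdot\nabla(b\cdot\omega)\rangle .$$
Both vanish outside $E$, and $\|w_0-b\|_{H^1}\lesssim\varepsilon$ by (5). The function $h'=h-\operatorname{div}w_0$ is small, has integral zero and vanishes outside $E$.

*Step 3: an integral equation.* On $B_1\times B_1$ consider the symmetric kernel $S(y,z)=s(y,\frac{z-y}{|z-y|})$, and let $S$ also denote its integral operator. For $y\in E$ one has $\int_{B_1}S(y,z)\,dz\lesssim\rho_0$. We fix $\rho_0$ so that $Sm\le\frac12$ on $E$ and so that $a\mapsto a\,Sm-m\,Sa$ has norm at most $\frac12$ on $L^\infty(E)$ and, by Schur's test, on $L^2(E)$. The equation
$$a-a\,Sm+m\,Sa=h'$$
then has a solution vanishing outside $E$, with $|a|\lesssim1$ and $\|a\|\lesssim\varepsilon$. Integrating it gives $\int a=0$.

Put $R_k^\pm a=\int_0^3a(x\pm t\omega)t^k\,dt$. The multiplier of $R^\pm_k$ is $O((1+|\omega\cdot\xi|)^{-1})$. Hence $R_k^\pm a$ and $R_k^\pm(m-\beta)$ are small by (4). On $B_1$ we have $Sa=|S^{n-1}|\langle sR^+_{n-1}a\rangle$, and similarly for $Sm$. Extended by these formulas, $Sa$ and $Sm$ are small. Therefore
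$$a=\frac{h'-m\,Sa}{1-\min(Sm,\frac12)}$$
is small.

*Step 4: the second correction.* Let $[y,z]$ be the vector measure carried by the oriented segment from $y$ to $z$. Its divergence is $\delta_y-\delta_z$. The field
$$w_1=\iint a(y)m(z)(1-S(y,z))\,[y,z]\,dy\,dz$$
therefore satisfies $\operatorname{div}w_1=h'$. The substitution $y=x-t\omega$, $z=x+t'\omega$ has Jacobian $(t+t')^{n-1}$, and gives
$$w_1=|S^{n-1}|\langle\omega F\rangle,\qquad F=(1-s)\sum_{k=0}^{n-1}\binom{n-1}{k}R_k^-a\;R^+_{n-1-k}m .$$
The function $F$ is small and vanishes a.e. outside $B_1\cap\{\varphi<\frac12\}$. In $B_2$ we have $\omega\cdot\nabla s=0$, $\omega\cdot\nabla R_0^-a=a$ and $\omega\cdot\nabla R_k^-a=kR^-_{k-1}a$ for $k\ge1$. The same formulas with opposite signs hold for $R_k^+m$. Thus $\omega\cdot\nabla F$ is small. By (5), $w=w_0+w_1$ has the required properties. ∎

## 4. Decomposition of the pressure

In Sections 4–6, $n\in\{2,3\}$ and, after a dilation, $D\subset B(0,1)$. In this section $\Omega\subset D$ is a smooth open set and $K=\mathbb R^n\setminus\Omega$. No constant depends on $\Omega$.

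### 4.1. Capacities

For $B=B(x,r)$, let $\varphi_B\in H^1_0(2B)$ be the capacitary potential of $K\cap\overline B$ in $2B$. Set
$$\gamma(x,r)=r^{2-n}\|\nabla\varphi_B\|^2,\qquad\mathcal W(x,r)=\sum_{2^{-k}\le r}\gamma(x,2^{-k}).$$
We use the following standard facts (see [18] for (C2)).

- **(C1)** $\gamma\lesssim1$, and $\gamma(x,r)\lesssim(r'/r)^n\gamma(x',r')$ if $B(x,r)\subset B(x',r')$.
- **(C2)** If $z\in H^1(2B)$ vanishes on $K\cap\overline B$, and $E\subset 2B$ has measure $\gtrsim r^n$, then $\gamma(x,r)r^{n-2}\langle z\rangle_E^2\lesssim\int_{2B}|\nabla z|^2$.
- **(C3)** $\varphi_B\gtrsim\gamma(x,r)$ on $B$.
- **(C4)** If $z\in H^1(2B)$ is nonnegative, vanishes on $K\cap2B$ and satisfies $-\Delta z\le\lambda$ in $\Omega\cap2B$, with $\lambda\ge0$, then $\sup_Bz\le(1-c\gamma(x,r))\sup_{2B}z+C\lambda r^2$.

Fact (C3) follows from the lower bound for the Green function of $2B$. Fact (C4) follows from (C3) by comparison with $(1-\varphi_B)\sup_{2B}z$ plus a paraboloid.

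The next inequality is due to Chen, Xiao, Yang, Yuan and Zhang [7] for the Newtonian capacity. We include a proof which also covers $n=2$.

**Lemma 2.** *Let $c_1>0$, and let $d(x)$ be the least $r\in2^{\mathbb Z}$ with $\gamma(x,r)\ge c_1$. Then $\|v/d\|\le C(c_1)\|\nabla v\|$ for $v\in H^1_0(\Omega)$.*

*Proof.* We may assume $v\ge0$. Let $U_r=(1-r^2\Delta)^{-1}v$ in $\mathbb R^n$, let $U_r^\Omega$ be its analogue with the Dirichlet condition in $\Omega$, and set $z_r=U_r-U_r^\Omega\ge0$. The spectral theorem, applied to $U_r-v$ and to $U_r^\Omega-v$, gives
$$\sum_{r\in2^{\mathbb Z}}r^{-2}\|z_r\|^2\lesssim\|\nabla v\|^2.$$

Let $B=B(x,r)$. On $2B$ one has $U_r\ge a:=c\langle v\rangle_B$. Let $y=\min(z_r,a)$, and let $\chi$ be a smooth cut-off between $B$ and $2B$. Since $0\le(a-y)\chi^2\le U_r^\Omega$, this is an admissible test function for the equation $z_r-r^2\Delta z_r=0$ in $\Omega$. It gives
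$$\int\chi^2|\nabla y|^2=-\int\Big(ay-\frac{y^2}2\Big)\Delta\chi^2+r^{-2}\int y(a-y)\chi^2\lesssim ar^{-2}\int_{2B}z_r .$$
As $\chi y=a$ on $K\cap\overline B$, we obtain $\gamma(x,r)\,a\lesssim\langle z_r\rangle_{2B}$.

Finally $v(x)\le\langle v\rangle_B+Cr\mathcal M|\nabla v|(x)$. Take $r=d(x)$, divide by $r$, square and integrate. ∎

### 4.2. Cubes

Let $Q$ be a dyadic cube with center $x_Q$ and side $\ell_Q$. Set
$$B_Q=B(x_Q,4\ell_Q),\qquad\varphi_Q=\varphi_{2B_Q},\qquad\gamma_Q=\gamma(x_Q,8\ell_Q),\qquad W_Q=2Q\times(\ell_Q/2,2\ell_Q).$$
The open boxes $W_Q$ cover $\mathbb R^n\times(0,\infty)$. Let $(\chi_Q)$ be a subordinate smooth partition of unity with $|d\chi_Q|\lesssim\ell_Q^{-1}$, where $d$ now denotes the differential in $(x,r)$. Two cubes are *neighbors* if their boxes meet.

We call $Q$ *thin* if $\gamma_Q\le\varepsilon_1$. The constant $\varepsilon_1$ is so small that $\langle\varphi_Q\rangle_Q\le\frac18$ and that Lemma 1 applies below, with $B_Q$ rescaled to $B_1$. All thin cubes lie in a fixed ball. We call $Q$ *free* if all its neighbors, including itself, are thin. Let $\mathcal T$ be the family of free cubes which have a non-free neighbor, and set
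$$\eta=\sum_{Q\text{ free}}\chi_Q,\qquad T=\bigcup_{Q\in\mathcal T}W_Q,\qquad\|G\|_T^2=\iint_T|G|^2\,\frac{dx\,dr}r .$$
Then $d\eta$ is supported in $T$ and $|d\eta|\lesssim1/r$. By (C1), there are a power $C_1$ of $2$ and $c_1>0$ such that
$$\gamma(y,C_1\ell_Q)\ge c_1\qquad\text{for }Q\in\mathcal T,\ y\in4B_Q.\tag{6}$$
Lemma 2 therefore gives $\|v/r\|_T\lesssim\|\nabla v\|$. With the notation $\{\eta,G\}=\partial_r\eta\,\nabla G-\partial_rG\,\nabla\eta$, we get
$$\iint|v|\,|\{\eta,G\}|\,dx\,dr\lesssim\|\nabla v\|\,\big\|1_{\{v\neq0\}}\,r\,dG\big\|_T\qquad\forall v\in H^1_0(\Omega)^n.\tag{7}$$

By (C4), $1-\varphi_Q(y)\le e^{-c\mathcal W(y,\ell_Q)}$ on $B_Q$. Hence, for a suitable $C_0$, the set
$$A_Q=\{y\in4B_Q:\mathcal W(y,\ell_Q)\le C_0\}$$
contains $B_{Q'}\cap\{\varphi_{Q'}<\frac12\}$ for every neighbor $Q'$ of $Q$. In particular $|A_Q\cap Q|\ge|Q|/2$ if $Q$ is thin.

If $Q^{(k)}$ denotes the $k$-th ancestor of $Q$, then
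$$\sum_Q\gamma_{Q^{(k)}}1_{A_Q}\lesssim1+k,\qquad\sum_{Q\in\mathcal T}1_{A_Q}\lesssim1.\tag{8}$$
Indeed, a point $y$ belongs to boundedly many $A_Q$ of each size, and for these $\gamma_{Q^{(k)}}\lesssim\gamma(y,C2^k\ell_Q)$. Moreover $\mathcal W(y,C2^k\ell_Q)\le C_0+C(1+k)$. This proves the first bound. The second follows in the same way from (6).

We write $N_Q(H)^2=|Q|^{-1}\int_{A_Q}|H|^2$.

### 4.3. The pressure at each scale

Let $p\in L^2(\Omega)$, $H\in L^2(\mathbb R^n)^{n\times n}$ and $g\in L^\infty(\mathbb R^n)^n$ satisfy
$$\int p\operatorname{div}v=\int H:\nabla v+\int g\cdot v\qquad\forall v\in H^1_0(\Omega)^n.\tag{9}$$
For thin $Q$, let $\psi_Q$ be associated with $\varphi_Q$ by Lemma 1. It vanishes a.e. on $K\cap B_Q$. Define
$$P_Q(x,r)=\frac{\int p\,\psi_Q\beta_{x,r}}{\int\psi_Q\beta_{x,r}}\quad\text{on }W_Q,\qquad P=\sum_{Q\text{ thin}}\chi_QP_Q .$$

**Lemma 3.** *If $Q$ is free, then*
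$$r|dP|\lesssim N_Q(H)+\ell_Q\|g\|_\infty\quad\text{on }W_Q.\tag{10}$$
*For every $\delta>0$ there is $q\in L^2(\Omega)$, with $\|q\|\lesssim\|H\|+\delta\|g\|_\infty$, such that for all $v\in H^1_0(\Omega)^n$,*
$$\int p\operatorname{div}v=\int q\operatorname{div}v+\iint_{r<\delta}v\cdot\{\eta,P\}\,dx\,dr-\int v\cdot(\eta\nabla P)(x,\delta)\,dx.\tag{11}$$

*Proof. Step 1: local estimates.* Let $p_0=\Delta^{-1}\operatorname{div}\operatorname{div}H$ and $H^*=(\mathcal M|H|^{3/2})^{2/3}\ge|H|$. Both have $L^2$ norm $\lesssim\|H\|$. Put
$$E_Q=\gamma_Q^{1/2}N_Q(H^*)+\ell_Q\|g\|_\infty .$$

Let $Q$ be thin, and let $\partial$ be $\partial_{x_i}$ or $\partial_r$. Then $\partial\beta_{x,r}=\operatorname{div}b$, with $b=-e_i\beta_{x,r}$ or $b=-(\cdot-x)\beta_{x,r}/r$ respectively. Apply Lemma 1, rescaled, to this $b$ and to $h=\partial\big(\psi_Q\beta_{x,r}/\int\psi_Q\beta_{x,r}\big)$. The resulting $w$ belongs to $H^1_0(\Omega)^n$, so
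$$\partial P_Q=\int H:\nabla w+\int g\cdot w .$$
This gives $r|dP_Q|\lesssim N_{Q'}(H)+\ell_Q\|g\|_\infty$ for every neighbor $Q'$ of $Q$.

When $\partial=\partial_r$, the field $b$ is the gradient of a test function, because $\beta$ is radial. Hence $\int H:\nabla b=\partial_r(p_0*\beta_r)(x)$. We split $\int H:\nabla(w-b)$ into two parts. On $\{\varphi_Q<\frac12\}$ we use Lemma 1. On $\{\varphi_Q\ge\frac12\}$ we have $\nabla w=0$, and by the Hölder and Sobolev inequalities,
$$\langle|H|\varphi_Q\rangle_{B_Q}\lesssim\gamma_Q^{1/2}\inf_QH^*\lesssim E_Q .$$
Thus $r|\partial_r(P_Q-p_0*\beta_r)|\lesssim E_Q$.

Now let $Q,Q'$ be thin neighbors. Compare each of $P_Q$ and $P_{Q'}$ with the mean of $p$ for the weight $\psi_Q\psi_{Q'}\beta_{x,r}$. Lemma 1 with $b=0$ gives, on $W_Q\cap W_{Q'}$,
$$|P_Q-P_{Q'}|\lesssim(\gamma_Q+\gamma_{Q'})^{1/2}\min\big(N_Q(H),N_{Q'}(H)\big)+\ell_Q\|g\|_\infty .$$
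These estimates prove (10), and also
$$\eta\,r\,|\partial_r(P-p_0*\beta_r)|\lesssim\sum_{Q\text{ thin}}E_Q1_{W_Q}.\tag{12}$$

*Step 2: the identity.* Set $q=-\int_0^\delta\eta\,\partial_rP\,dr$. On a compact subset of $\Omega$, we have $\eta=1$ and $P=p*\beta_r$ for small $r$. For $v\in C_c^\infty(\Omega)^n$,
$$\frac d{dr}\int\eta\,v\cdot\nabla P=\int v\cdot\{\eta,P\}-\int\eta\,\partial_rP\operatorname{div}v .$$
Integration over $(0,\delta)$ gives (11). By (7), (8) and (10), it extends to $H^1_0(\Omega)^n$ once $q$ is estimated.

*Step 3: the estimate of $q$.* An integration by parts in $r$ gives
$$\Big|\int_0^\delta\eta\,\partial_r(p_0*\beta_r)\,dr\Big|\lesssim\mathcal Mp_0+\sum_{Q\in\mathcal T}1_{2Q}\inf_Q\mathcal Mp_0 .$$
By (8), the integral of the last sum against $h\ge0$ is $\lesssim\int\mathcal Mp_0\,\mathcal Mh$. This part of $q$ therefore has norm $\lesssim\|H\|$.

In (12), the terms containing $g$ contribute $\lesssim\delta\|g\|_\infty$. Since $\langle h\rangle_{2Q}\lesssim\langle\mathcal Mh\rangle_Q$, it remains to prove that for $0\le h\in L^2$,
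$$\sum_{Q\text{ thin}}|Q|\langle h\rangle_Q\,\gamma_Q^{1/2}N_Q(H^*)\lesssim\|h\|\,\|H^*\|.\tag{13}$$

We select principal cubes, starting from the maximal thin cubes. The successors of a principal cube $S$ are the maximal thin $Q\subset S$ such that $\langle h\rangle_Q>4\langle h\rangle_S$ or $\langle\varphi_S\rangle_Q>\frac12$. They cover at most half of $S$, so $\sum_S|S|\langle h\rangle_S^2\lesssim\|h\|^2$.

Let $\mathcal Q_k(S)$ consist of the thin cubes of side $2^{-k}\ell_S$ whose smallest principal ancestor is $S$. By (C2) applied to $1-\varphi_S$,
$$\sum_{Q\in\mathcal Q_k(S)}|Q|\gamma_Q\lesssim4^{-k}\ell_S^2\|\nabla\varphi_S\|^2\lesssim4^{-k}|S|\gamma_S .$$
Two applications of Cauchy–Schwarz now bound the left-hand side of (13) by
$$C\sum_{k\ge0}2^{-k}\Big(\sum_S|S|\langle h\rangle_S^2\Big)^{1/2}\Big(\sum_Q\gamma_{Q^{(k)}}\int_{A_Q}|H^*|^2\Big)^{1/2}.$$
We conclude by (8). ∎

## 5. Proof of Theorem 2

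Along an increasing exhaustion of $\Omega$ by smooth open sets, the solutions of (1) and (3) converge strongly. We may therefore assume that $\Omega$ is smooth.

Let $\tau\in H^1_0(\Omega)$ solve $-\Delta\tau=1$, so that $0\le\tau\le1$. Testing with $v^2/\tau$ gives
$$\int_\Omega v^2\Big(\frac1\tau+\frac{|\nabla\tau|^2}{\tau^2}\Big)\lesssim\|\nabla v\|^2\qquad\forall v\in H^1_0(\Omega).\tag{14}$$
Put $\tau_Q=\sup_{4B_Q}\tau$ and
$$e(s,t)=\sum_{Q\in\mathcal T,\ s\le\tau_Q<t}\ \int_{A_Q}|H|^2 .$$

The next lemma is where the restriction $n\le3$ is essential.

**Lemma 4.** *For $\sigma,t\in(0,1)$ there is $\Lambda(\sigma,t)\ge1$, independent of $\Omega$, with the following property. If (9) holds with $g=0$, there is $p_1$ with $\|p_1\|\le\Lambda(\sigma,t)\|H\|$ such that*
$$\Big|\int(p-p_1)\operatorname{div}v\Big|\lesssim\big(\sigma\|H\|+e(s,t)^{1/2}\big)\|\nabla v\|$$
*for all $s\in[0,t)$ and all $v\in H^1_0(\Omega)^n$ which vanish on $\{\tau<s\}$.*

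*Proof.* Let $\mathcal T_t=\{Q\in\mathcal T:\tau_Q\ge t\}$. Constants denoted by $C_t$ depend on $t$.

*Step 1: Wiener sums.* Let $Q\in\mathcal T_t$ and $m(r)=\sup_{B(x_Q,r)}\tau$. For $r\ge16\ell_Q$ we have $m(r)\ge t$, so (C4) gives $m(r)\le(1-c\gamma(x_Q,r)+Cr^2/t)\,m(2r)$. Hence
$$\sum_{\ell_Q\le2^{-k}\le1}\gamma(x_Q,2^{-k})\le C_t.\tag{15}$$
It follows that, for $R\ge1$,
$$\sum_{Q\in\mathcal T_t}1_{B(x_Q,R\ell_Q)}\le C_tR^6.\tag{16}$$
Indeed, consider finitely many of these balls containing a given point, and let $Q_0$ be the smallest of their cubes. Each of the cubes satisfies $\gamma(x_{Q_0},CR\ell_Q)\gtrsim R^{-n}$, by (6) and (C1). By (15) there are at most $C_tR^n$ different sizes. There are $\lesssim R^n$ cubes of each size.

*Step 2: a separating sphere.* Fix $Q\in\mathcal T_t$. For an integer $l\ge2$ put $\rho=2^l\ell_Q$ and $a=2^{-10l}\ell_Q$. Call $l$ *blocked* if the intervals
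$$\big[\,|x-x_Q|-r,\ |x-x_Q|+r\,\big],\qquad(x,r)\in T,\quad a\le r\le8\rho,$$
cover $[\rho,2\rho]$. We claim that a blocked $l$ satisfies
$$\gamma(x_Q,C_2\rho)\gtrsim1/l,\tag{17}$$
where $C_2$ is a fixed power of $2$.

By Vitali's lemma there are points $(x_i,r_i)$ whose intervals are disjoint, meet $[\rho,2\rho]$, and satisfy $\sum r_i\approx\rho$. Let $\nu$ spread the mass $r_i$ uniformly over $B(x_i,r_i)$, for each $i$. The image of $\nu$ under $x\mapsto|x-x_Q|$ has bounded density. Therefore $\nu(B(y,s))\lesssim s$ for all $y$ and $s$. In addition, $\nu$ has density $\lesssim a^{1-n}$.

The Green potential of $\nu$ in $B(x_Q,2C_2\rho)$ is thus $\lesssim\log(\rho/a)\lesssim l$ if $n=3$, and $\lesssim\rho$ if $n=2$. In both cases the energy of $\nu$ is $\lesssim\rho^{4-n}l$. For $C_2$ large, (6), (C3) and the maximum principle show that $\varphi=\varphi_{B(x_Q,C_2\rho)}\gtrsim1$ on the support of $\nu$. Hence
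$$\rho\lesssim\int\varphi\,d\nu\lesssim\|\nabla\varphi\|\,(\rho^{4-n}l)^{1/2},$$
which is (17).

Fix $l_0\ge2$. Since $\sum1/l=\infty$, (15) and (17) provide $l_1=l_1(l_0,t)$ such that some $l\in[l_0,l_1]$ is not blocked, provided $C_2\,2^{l_1}\ell_Q\le1$.

*Step 3: cut-off functions.* In that case choose such an $l$ and an uncovered radius $\rho'\in[\rho,2\rho]$. Set $\zeta'_Q=\xi_1(|x-x_Q|)\,\xi_2(r)$, where $\xi_1$ and $\xi_2$ decrease linearly from $1$ to $0$ on $[\rho',\rho'+a]$ and $[4\rho,8\rho]$ respectively.

Since $\rho'$ is uncovered, $T$ contains no point with $|x-x_Q|\le3\rho$ and $4\rho\le r\le8\rho$. It also contains no point with $\rho'\le|x-x_Q|\le\rho'+a$ and $a\le r\le8\rho$. So on $T$, $d\zeta_Q'$ is supported in the part $r<a$ of this shell, and
$$\|r\,d\zeta'_Q\|_T^2\lesssim\rho^{n-1}a\le2^{-8l}|Q|.$$
If $C_2\,2^{l_1}\ell_Q>1$, set $\zeta'_Q=1$. In both cases, $\zeta'_Q$ vanishes on $T$ unless $|x-x_Q|<R\ell_Q$ and $r<R\ell_Q$, where $R=C2^{l_1}$.

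Let $\zeta_Q=\zeta'_Q\,\xi_3(r)$, where $\xi_3$ increases from $0$ to $1$ on $[e^{-J}\ell_Q/2,\ell_Q/2]$, linearly in $\log r$. Then $\zeta_Q=1$ on $W_Q$.

Let $I_Q$ be the interval $P(W_Q)$. By (10) and (8), $\sum|I_Q|^2|Q|\lesssim\|H\|^2$. We use (16), grouping the cubes according to $l$ for the terms $d\zeta'_Q$, and obtain
$$\Big\|\sum_{Q\in\mathcal T_t}|I_Q|\,r|d\zeta_Q|\Big\|_T\le C_t\Big(\sum_{l\ge l_0}2^{3l-4l}+R^5J^{-1/2}\Big)\|H\|\le\sigma\|H\|.\tag{18}$$
The last inequality holds if we choose first $l_0$ and then $J$ large enough.

*Step 4: truncation of the pressure.* On $T$ define
$$Z(x,r,\lambda)=\max_{Q\in\mathcal T_t}\zeta_Q(x,r)1_{I_Q}(\lambda),\qquad\Phi(x,r)=\int_{-\infty}^{P(x,r)}Z(x,r,\lambda)\,d\lambda .$$
The maximum is locally finite, $\Phi$ is locally Lipschitz, and $0\le\Phi\le\sum|I_Q|\zeta_Q$. We have $0\le Z\le1$, and $Z=1$ on $W_Q\times I_Q$. With $T_t=\bigcup_{\mathcal T_t}W_Q$, it follows that a.e. on $T$,
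$$|d(P-\Phi)|\le1_{T\setminus T_t}|dP|+\sum_{Q\in\mathcal T_t}|I_Q||d\zeta_Q|.\tag{19}$$

Note that $\{\eta,\Phi\}=\nabla(\Phi\,\partial_r\eta)-\partial_r(\Phi\nabla\eta)$. Take $\delta$ in (11) so large that $\eta=0$ for $r\ge\delta$, and set $p_1=q-\int\Phi\,\partial_r\eta\,dr$. Then
$$|p_1-q|\lesssim(1+J+\log R)\sum_{Q\in\mathcal T_t}|I_Q|1_{B(x_Q,R\ell_Q)},$$
so $\|p_1\|\le\Lambda(\sigma,t)\|H\|$ by (16). Moreover
$$\int(p-p_1)\operatorname{div}v=\iint v\cdot\{\eta,P-\Phi\}\,dx\,dr,$$
first for test fields and then by density. The lemma follows from (7), (19), (10) and (18). ∎

*End of the proof of Theorem 2.* Let $\|f\|\le1$. Let $p\in L^2(\Omega)$ be a pressure for (1), and let $z\in H^1_0(\Omega)^n$ solve $-\Delta z=f$. Then (9) holds with $g=0$ and $H=\nabla(u-z)$, and $\|H\|\lesssim1$.

Fix $\sigma\in(0,1)$. Let $t_0=\sigma^2$, and choose $t_{i+1}\le t_i^2$ with $\Lambda(\sigma,t_i)\le\sigma|\log t_{i+1}|$. This sequence depends only on $\sigma$. By (8) there is $i\le\sigma^{-2}$ with $e(t_{i+1},t_i)\lesssim\sigma^2$.

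Let $\chi$ equal $1$ for $\tau\le t_{i+1}$, vanish for $\tau\ge t_{i+1}^{1/2}$, and be affine in $\log\tau$ in between. By (14),
$$\|\chi u\|\lesssim\sigma,\qquad\Lambda(\sigma,t_i)\,\big\||u|\nabla\chi\big\|\lesssim\sigma .$$
Apply Lemma 4 with $t=t_i$, $s=t_{i+1}$ and $v=(1-\chi)u$. Since $\operatorname{div}v=-u\cdot\nabla\chi=-\operatorname{div}(\chi u)$, it gives $|\int p\operatorname{div}(\chi u)|\lesssim\sigma$. Testing the Stokes system with $\chi u$ then yields $\int\chi|\nabla u|^2\lesssim\sigma$. Testing the equation of $z$ with $\chi z$ gives the same bound for $z$. By (8),
$$e(0,t_{i+1})\lesssim\int_{\{\tau<t_{i+1}\}}|H|^2\lesssim\sigma .$$

Apply Lemma 4 again, with $t=t_{i+1}$, $s=0$ and $v=u^\alpha-u$. For some $\Lambda_\sigma$ depending only on $\sigma$,
$$\|\nabla v\|^2+\alpha\|\operatorname{div}v\|^2=-\int p\operatorname{div}v\lesssim\Lambda_\sigma\|\operatorname{div}v\|+\sigma^{1/2}\|\nabla v\| .$$
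Hence $\|\nabla(u^\alpha-u)\|^2\lesssim\sigma+\Lambda_\sigma^2/\alpha$. ∎

## 6. Proof of Theorem 1

By exhaustion and a diagonal argument, we may replace each $\Omega_j$ by a smooth open subset without changing the limits of (1) or of (3), $\alpha\in\mathbb N$. We take the subsequence given by Theorem A, and set $M_\alpha=I$ on $\{w_*=0\}$.

*Step 1: monotonicity.* Let $\alpha<\alpha'$ and $v\in X^n$. Take a recovery sequence $v_j\rightharpoonup v$ for the energy of index $\alpha'$. The lower bound for the energy of index $\alpha$, together with $\liminf\|\operatorname{div}v_j\|\ge\|\operatorname{div}v\|$, gives
$$\int M_\alpha v\cdot v\,d\mu\le\int M_{\alpha'}v\cdot v\,d\mu .$$
Choosing $v=w_*\chi e$, with $\chi$ smooth and $e$ constant, shows that $M_\alpha\le M_{\alpha'}$ $\mu$-a.e.

*Step 2: a bound independent of $\alpha$.* Fix $\alpha$ and $f\in C_c^\infty(D)^n$. Let $u_j\rightharpoonup u$ be the solutions of (3), and set $p_j=-\alpha\operatorname{div}(u_j-u)$ and $G=\nabla u+\alpha(\operatorname{div}u)I$. For $v\in H_0^1(\Omega_j)^n$,
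$$\int p_j\operatorname{div}v=\int\nabla(u_j-u):\nabla v+\int G:\nabla v-\int f\cdot v.\tag{20}$$
The convergence of the energies gives
$$\limsup\|\nabla(u_j-u)\|^2\le E:=\int M_\alpha u\cdot u\,d\mu .$$
Let $\sigma>0$. Approximating $G$ in $L^2$ by a test field, we put (20) in the form (9), with $\limsup\|H_j\|\le E^{1/2}+\sigma$ and with a bounded $g$ independent of $j$.

Take $v_j\in H^1_0(\Omega_j)^n$ with $v_j\rightharpoonup u$ and $\|\nabla v_j\|\to\|u\|_X$, and apply (11) to $p_j$ and $v_j$. For fixed $\delta$ the last term of (11) tends to zero. Indeed $p_j\to0$ in $H^{-1}(\mathbb R^n)$, while the weights defining $P$ and $\nabla P$ at height $\delta$ are bounded in $H^1$. By Lemma 3, (7) and (8), the other terms are $\lesssim(\|H_j\|+\delta\|g\|_\infty)\|\nabla v_j\|$. Letting $j\to\infty$, $\delta\to0$ and $\sigma\to0$, in this order, we get
$$\limsup\Big|\int p_j\operatorname{div}v_j\Big|\lesssim E^{1/2}\|u\|_X .$$

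Since $\int f\cdot u-\int G:\nabla u=E$, identity (20) gives $E\lesssim E^{1/2}\|u\|_X$. The limits $u$ so obtained are dense in $X^n$. Hence
$$\int M_\alpha v\cdot v\,d\mu\lesssim\|v\|_X^2\qquad\forall v\in X^n .$$
Taking $v=w_*e$ shows that $M=\lim M_\alpha$ is finite $\mu$-a.e. By monotone convergence, $M$ satisfies the bounds of Theorem 1.

*Step 3: conclusion.* Let $f\in L^2(D)^n$, and let $U^\alpha$ be the limit in $j$ of the solutions of (3). The $U^\alpha$ are bounded in $X^n$, and $\operatorname{div}U^\alpha\to0$. For $v\in\mathcal E$,
$$\Big|\int(M-M_\alpha)U^\alpha\cdot v\,d\mu\Big|\lesssim\|U^\alpha\|_X\Big(\int(M-M_\alpha)v\cdot v\,d\mu\Big)^{1/2}\longrightarrow0 .$$
So $U^\alpha$ converges weakly to the solution of (2). By Theorem 2, the limits in $j$ and in $\alpha$ can be exchanged. This proves the theorem for $f\in L^2(D)^n$, and then for all $f$ by density. ∎

## 7. Proof of Theorem 3

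We connect many small nozzles to a single tube. Closing this tube changes the limit by a nonzero operator of rank one, which is impossible for two Brinkman problems. Orthogonality refers to the scalar product $(u,v)=\int\nabla u:\nabla v$.

*Step 1: the network.* Let $m\ge1$, $\ell=16^{-2m}$ and $N=\ell^{2-n}$. We select $16$-adic cubes in $[0,1]^{n-1}$, starting from the unit cube at level $0$. A selected cube of level $k$ has $2\cdot16^{n-2}$ selected children if $k<m$, and $16^{n-2}/2$ if $m\le k<2m$. The number of selected cubes of level $k$ is
$$N_k=16^{k(n-2)}\,2^{\min(k,2m-k)},\qquad N_{2m}=N.$$

Join the point $(x_Q,-\ell_Q)\in\mathbb R^n$ of each selected cube to that of its parent, and reflect this tree in $\{x_n=0\}$. Join each leaf to its mirror image by a vertical *stem*. Join the two roots $(x_0,\pm1)$ by a polygonal *trunk* through $(x_0+2e_1,\pm1)$.

Let $\theta=\frac{n-2}{n-1}$, and let $\kappa>0$ be small. At a point $y$ of this graph, define the radius $a(y)$ to be $\kappa\ell$ on the stems, $\kappa\ell(|y_n|/\ell)^\theta$ on the trees, and $\kappa\ell^{1-\theta}$ on the trunk. Let $\mathcal C$ be the union of the balls $B(y,a(y))$. After a dilation, $D=B(0,R)$ and $\overline{\mathcal C}\subset B(0,R/8)$. We set
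$$\Omega^{\rm o}=D\setminus(\partial\mathcal C\cap\{x_n\le0\}).$$
In each ball $B_i=B((x_Q,0),\ell/2)$ associated with a leaf, the obstacle is a hollow half-cylinder, open at the top.

Let $\Phi(v)$ be the downward flux of $v$ through the trunk at $x_n=-\frac14$, and let $q_i(v)$ be its upward flux through the $i$-th stem. On $V(\Omega^{\rm o})$ we have $\sum q_i=\Phi$. Let $V^{\rm c}=V(\Omega^{\rm o})\cap\ker\Phi$.

*Step 2: three estimates.* Write $h=2m-k$ for the height of level $k$ above the leaves, so that $16^{(n-9/4)h}\le N/N_k\le16^{(n-2)h}$. The stems and the trunk count as edges with $h=0$ and $h=2m$.

(a) A tube of length $L$ and radius $a\lesssim L$ has capacity $\lesssim La^{n-3}$. The tubes of level $k$ therefore have total capacity
$$\lesssim\kappa^{n-3}\frac{N_k}N16^{h+(n-3)\theta h}\le\kappa^{n-3}16^{(\frac14-\frac{n-3}{n-1})h}.$$
The sum over $h$ is $\lesssim\kappa^{n-3}$, because $n\ge4$. Every $v\in\mathcal V(D)$ agrees on $B(0,R/4)$ with some $b\in\mathcal V(B(0,R/2))$. Apply Lemma 1 to $b$ with zero divergence, and add $v-b$. We obtain a divergence-free $\tilde v$, compactly supported in $D\setminus\overline{\mathcal C}$, with
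$$\|\nabla(\tilde v-v)\|^2\le C(v)\kappa^{n-3}.\tag{21}$$

(b) To an edge $y(t)$, with radius $a(t)$, associate the field
$$\int\Big(y'+a'\,\frac{x-y}a\Big)\beta_{y,a}(x)\,dt .$$
It is smooth, compactly supported in $\mathcal C$, and has energy $\lesssim La^{-n-1}$. Its divergence is the difference of the values of $\beta_{y,a}$ at the two ends. Add these fields, with weight $\ell/N_k$ at level $k$, oriented along the circuits which descend the trunk and rise through the stems. The sum belongs to $\mathcal V(\Omega^{\rm o})$ and has flux $\Phi=\ell$. Its part of level $k$ has energy
$$\lesssim\kappa^{-n-1}\frac N{N_k}16^{h-(n+1)\theta h}\le\kappa^{-n-1}16^{-\frac{n-3}{n-1}h}.$$
Hence the element $J$ of least energy in $V(\Omega^{\rm o})$ with $\Phi(J)=\ell$ satisfies
$$\|\nabla J\|^2\lesssim\kappa^{-n-1},\qquad J\perp V^{\rm c}.\tag{22}$$

(c) For $y_i\in B_i$ and $\sigma\le1$, the function $(\sigma\ell)^{-2}\sum_i1_{B(y_i,\sigma\ell)}$ has Newtonian potential $\lesssim\sum_k16^{k(n-2)}/N_k\lesssim1$. By the trace inequality for measures with bounded potential [18],
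$$(\sigma\ell)^{-2}\sum_i\int_{B(y_i,\sigma\ell)}|z|^2\lesssim\|\nabla z\|^2\qquad\forall z\in H^1_0(D).\tag{23}$$
Let $|z|_i$ be the $H^1$ norm of $z$ on $B_i$, after $B_i$ is rescaled to unit size. Then (23) gives $N^{-1}\sum_i|z|_i^2\lesssim\|\nabla z\|^2$.

*Step 3: the flows near the nozzles.* Poincaré's inequality on the cross-sections shows that $J$ has energy $\gtrsim q_i(J)^2\ell(\kappa\ell)^{-n-1}$ in the $i$-th stem. By (22), the numbers $q_i(J)\ell^{1-n}$ have mean $1$ and mean square $\lesssim1$. So at least $c_0N$ of them are $\ge\frac12$, with $c_0$ independent of $\kappa$ and $m$.

For $\xi\in\mathbb R^n$ choose $v^\xi\in\mathcal V(D)$, linear in $\xi$ and equal to $\xi$ on $B(0,R/4)$. Let $u^\xi=U\xi$ be its projection on $V^{\rm c}$. Both $J$ and $u^\xi$ solve the homogeneous Stokes system in $B_i\cap\Omega^{\rm o}$. Let $B'_i=B((x_Q,\ell/4),\ell/16)$, so that $2B_i'$ is compactly contained in the upper half of $B_i$.

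We now fix $\kappa$ small, and allow the constants to depend on it. By (21)–(23), Chebyshev's inequality and interior estimates, at least $c_0N/2$ indices satisfy
$$q_i(J)\ge\tfrac12\ell^{n-1},\qquad|J|_i\le C,\qquad|U-I|+\ell|\nabla U|\le\tfrac12\ \text{ on }2B'_i .$$
For these indices, $|J|+\ell|\nabla J|\le C$ on $2B_i'$.

Moreover $|J(y_i)|\ge c$ at some $y_i\in B'_i$. Otherwise, a weak $H^1$ limit of rescaled fields would be a Stokes flow in a fixed connected open set, vanishing on a ball and having nonzero flux through the stem. This contradicts analyticity. Thus the vectors $\xi_i=U(y_i)^{-1}J(y_i)$ satisfy $c\le|\xi_i|\le C$.

*Step 4: a nonzero coupling.* Let $\sigma>0$ be small. There are $\xi$, with $c\le|\xi|\le C$, and a set $\mathcal I$ of at least $c\sigma^nN$ of these indices such that $|\xi_i-\xi|\le\sigma$ for $i\in\mathcal I$. Let $\Sigma=\bigcup_{i\in\mathcal I}\overline B(y_i,\sigma\ell)$.

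For $z$ smooth and divergence-free on the balls $2B_i'$, let $\Pi z$ be the element of least energy of $V^{\rm c}$ which equals $z$ on $\Sigma$. On $V^{\rm c}$, this is the orthogonal projection onto the complement of the fields which vanish on $\Sigma$. Put $\Theta=|\mathcal I|(\sigma\ell)^{n-2}$. Inequality (23) gives the first estimate below, and divergence-free cut-offs in the doubled balls give the other two:
$$\|\nabla\Pi u^\xi\|^2\gtrsim\Theta,\qquad\|\nabla\Pi(J-u^\xi)\|^2\lesssim\sigma^2\Theta,\qquad\|\nabla\Pi J\|^2\lesssim\Theta .$$
For $\sigma$ fixed small enough, independently of $m$,
$$(v^\xi,\Pi J)=(\Pi u^\xi,\Pi J)\gtrsim\Theta\ge c(\sigma)>0 .$$
Hence one of the two fields $J$ and $J-\Pi J$ has a scalar product with $v^\xi$ bounded away from zero.

In the second case, we remove $\Sigma$ from $\Omega^{\rm o}$, redefine $V^{\rm c}$ accordingly, and replace $J$ by $J-\Pi J$. Since $\Sigma$ has capacity $\lesssim\sigma^{n-2}$, the fields $\tilde v$ of (21) can be chosen to vanish near $\Sigma$ as well, and they remain bounded in $m$.

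In both cases $V(\Omega^{\rm o})=V^{\rm c}\oplus\mathbb RJ$, the sum being orthogonal. Along a subsequence, $J/\|\nabla J\|\rightharpoonup J_\infty\ne0$.

*Step 5: closing the trunk.* Let $\Omega^{\rm c}$ be $\Omega^{\rm o}$ without the cross-section of the trunk at $x_n=-\frac14$. Along a further subsequence, the Dirichlet energies on $V(\Omega^{\rm o})$ and $V(\Omega^{\rm c})$ $\Gamma$-converge for the weak topology. Call their limits $F^{\rm o}$ and $F^{\rm c}$. The solutions of (1) then converge for every $f$.

The energy on $V^{\rm c}\supset V(\Omega^{\rm c})$ also converges to $F^{\rm c}$. To see this, take a bounded sequence in $V^{\rm c}$. On each side of the cross-section, there is a portion of the trunk, of length equal to its radius, which carries energy $o(1)$. Since the flux is zero, we can cut off in these two portions, correct the divergence there by Bogovskii's operator, and put zero between them. The new fields belong to $V(\Omega^{\rm c})$ and have the same weak limit. Their energy is larger by at most $o(1)$.

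The orthogonal decomposition of Step 4 now gives
$$F^{\rm o}(v)=\min_{t\in\mathbb R}\big(F^{\rm c}(v-tJ_\infty)+t^2\big),$$
and the two limit solutions differ by $\langle f,J_\infty\rangle J_\infty$. By (21), both energies are finite on $\mathcal V(D)$. On this space $F^{\rm c}-F^{\rm o}$ is therefore the square of a linear form, possibly zero.

Assume that both sequences obey Brinkman's law. Then $M^{\rm c}\mu^{\rm c}$ and $M^{\rm o}\mu^{\rm o}$ are matrix Radon measures without atoms. Their difference $\nu$ is not zero, since $J_\infty\ne0$. So there are a unit vector $e$ and functions $\chi_1,\chi_2\in C_c^\infty(D)$, with disjoint supports, such that $\int\chi_i^2\,e\cdot d\nu\,e\ne0$.

Let $e'\perp e$ be a unit vector. For $\phi\in\{0,\pi/2\}$, the fields
$$k^{-1}(e\,\partial_{e'}-e'\partial_e)\big(\chi_i\sin(k\,e'\!\cdot x+\phi)\big)=\chi_i\cos(k\,e'\!\cdot x+\phi)\,e+O(1/k)$$
belong to $\mathcal V(D)$. For large $k$ and each $i$, one of the two phases gives a field on which $F^{\rm c}-F^{\rm o}$ is not zero. The two fields so obtained have disjoint supports, so they are orthogonal for this form. The form thus has rank at least two, a contradiction.

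Hence one of the two sequences $(\Omega^{\rm o})$, $(\Omega^{\rm c})$ does not obey Brinkman's law. ∎
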